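\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\newcommand\CC{\mathbb C}
\newcommand\RR{\mathbb R}
\newcommand\FF{\mathbb F}
\newcommand\cH{\mathcal H}
\newcommand\cE{\mathcal E}
\newcommand\cN{\mathcal N}
\newcommand\cO{\mathcal O}
\newcommand\la{\lambda}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\osc}{osc}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Generalized thermalization of the XXZ chain]
{Generalized thermalization of the XXZ chain\\ with and without $U(1)$ symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
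We prove generalized eigenstate thermalization for the closed XXZ spin-$\frac12$ chain with anisotropy $\Delta>1$. The twist is either diagonal or antiperiodic; the latter breaks the $U(1)$ symmetry and leads to an inhomogeneous T-Q equation. Along every sequence of eigenvectors whose magnetization converges and whose higher spin charges have nonzero limits, all local spin-conserving correlation functions converge. The limit depends only on these data and is computed from a linear integral system. It follows that, after a quench from any periodic product state, the diagonal ensemble converges to the complete generalized Gibbs ensemble. The proof uses neither Bethe roots nor the string hypothesis.
\end{abstract}

\maketitle

\section{Introduction}

The spectral problem of XXZ spin-$\frac12$ chains without $U(1)$ symmetry has been solved by the off-diagonal Bethe ansatz \cite{CYSW}, by separation of variables \cite{FKN,NT15} and by the modified algebraic Bethe ansatz. Avan, Belliard, Grosjean and Pimenta \cite{ABGP} proved the off-shell equation of the last method on the segment. They regarded the Bethe vectors as a first step towards correlation functions, and named closed chains without $U(1)$ symmetry as a further target. For recent work on the segment see \cite{BBR,NT26}. The thermodynamic limit is a serious obstacle to this program, since the Bethe equations contain an inhomogeneous term. Even with $U(1)$ symmetry, the usual treatment of highly excited states rests on the string hypothesis \cite{Tak}.

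\vspace{0.1cm}

Behind this difficulty lies a basic question. On what data do the local correlation functions of an arbitrary eigenvector of a long chain depend, and how are they computed from these data?

\vspace{0.1cm}

The expected answer is {\it generalized eigenstate thermalization} \cite{CCR,CE}: only the densities of the conserved charges matter. It would explain why an integrable system relaxes to a {\it generalized Gibbs ensemble} (GGE) \cite{RDYO}. For the XXZ chain with $\Delta>1$, the local charges were found to be insufficient \cite{Wou,Poz14}. The charges generated by the fused transfer matrices \cite{IMP} were then proposed as a complete set \cite{Ili15,Ili16}. Mesty\'an and Pozsgay \cite{MP} conjectured formulas for the correlation functions in terms of string densities. These statements are well supported by exact finite size formulas \cite{Poz17} and by numerics. Rigorous results are available for free systems, see {\it e.g.} \cite{CDEO}, and for typical eigenvectors in an energy shell \cite{BKL,Mori}. The eigenvectors populated by a quench are in general not typical. To our knowledge, neither generalized eigenstate thermalization nor the GGE has been proved for the interacting chain.

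\vspace{0.1cm}

Here we prove both, for every $\Delta>1$, for the closed chain with a diagonal or an antiperiodic twist. Theorem \ref{T1} treats {\it every} sequence of eigenvectors whose magnetization converges and whose charges have a nonzero limit at each fusion level. All local spin-conserving correlation functions then converge, and the limit is determined by these data. Theorem \ref{T2} shows that a quench from any periodic product state, such as the N\'eel or the dimer state, satisfies this hypothesis with probability tending to one. Its diagonal ensemble therefore converges to the GGE. For prime lengths and a generic diagonal twist, so does the infinite time average. The proof has four steps:
\begin{itemize}
\item The fused monodromy matrices are unitary on a line. Together with the maximum principle and the T-system, this forces the zeros of their traces in a strip to be real and simple.
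\item Three one- and two-site correlation functions solve the linearized T-system. Cauchy's formula turns this system into linear integral equations, whose solution is unique.
\item Every local correlation function is a universal polynomial in these three functions. The reason is that they are closed forms for the commuting flows, and the exterior products of these forms account for all local operators.
\item In a product state the charges obey a law of large numbers. Their limits are not rational functions, so they cannot vanish.
\end{itemize}

Section \ref{sQISM} recalls the fused transfer matrices. Sections \ref{sHoles} and \ref{sLin} contain the first two steps. The main theorems are obtained in section \ref{sMain} from the factorization formula, which is proved in section \ref{sProof}. Section \ref{sConn} relates the results to other methods, and section \ref{sCon} lists what remains open. Auxiliary functions are collected in appendix \ref{App}.

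\section{Quantum inverse scattering and fusion}\label{sQISM}

Fix $\eta>0$ and $\Delta=\cosh\eta$. The Hamiltonian acts on $\cH=(\CC^2)^{\otimes N}$ by
\begin{equation}\label{H}
H=\sum_{j=1}^N\big(\sigma^x_j\sigma^x_{j+1}+\sigma^y_j\sigma^y_{j+1}+\Delta\,\sigma^z_j\sigma^z_{j+1}\big),
\qquad \sigma^a_{N+1}=(G\sigma^aG^{-1})_1 .
\end{equation}
The twist is {\it diagonal}, $G=e^{i\kappa\sigma^z/2}$ with $\kappa\in\RR$, or {\it antiperiodic}, $G=i\sigma^x$. An operator on $(\CC^2)^{\otimes n}$ is {\it neutral} if it commutes with $\sum_j\sigma^z_j$. We write $\la^\pm=\la\pm i\eta/2$ and $F^\pm(\la)=F(\la^\pm)$.

For an integer $s\ge0$, let $V_s$ have the orthonormal basis $|\mu\rangle$, $\mu=-\frac s2,\dots,\frac s2$. Put $S^z|\mu\rangle=\mu|\mu\rangle$, $S^-=(S^+)^\dagger$ and
\[
\sinh\eta\; S^+|\mu\rangle=\Big(\sinh^2\tfrac{(s+1)\eta}2-\sinh^2\big((\mu+\tfrac12)\eta\big)\Big)^{1/2}|\mu+1\rangle .
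\]
The Lax operator on $V_s\otimes\CC^2$ and its normalized form are
\[
L_s(\la)=\begin{pmatrix}\sin(\la+i\eta S^z)& i\sinh\eta\,S^-\\ i\sinh\eta\,S^+&\sin(\la-i\eta S^z)\end{pmatrix},
\qquad \ell_s(\la)=\frac{L_s(\la)}{n_s(\la)},
\]
with the scalar $n_s$ given by (\ref{ns}). The twist acts on $V_s$ by $G_s=e^{i\kappa S^z}$ or by $G_s|\mu\rangle=i^s|-\mu\rangle$. The monodromy and transfer matrices are
\[
M_s(\la)=G_s\,\ell_{s,N}(\la)\cdots\ell_{s,1}(\la),\qquad t_s(\la)=\tr_{V_s}M_s(\la).
\]
They are holomorphic for $|\Im\la|<(s+2)\eta/2$, and $t_0=(\sin\la/n_0)^N$ is a scalar. All the $t_s(\la)$ commute.

\begin{lem}\label{Lunit}
For real $x$, the operators $\ell_s(x^+)$ and $M_s(x^+)$ are unitary. For $|\Im\la|\le\eta/2$ the entries of $M_s(\la)$ have norm at most $1$, so that $\|t_s(\la)\|\le s+1$. Moreover $t_s(\bar\la)=t_s(\la)^\dagger$ and $t_s(\la+\pi)=\pm t_s(\la)$.
\end{lem}

\begin{proof}
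The matrix $L_s(x^+)$ is a direct sum of two scalars $\sin(x+i\frac{s+1}2\eta)$ and of blocks $\left(\begin{smallmatrix}a&ib\\ ib&\bar a\end{smallmatrix}\right)$. Here $a=\sin(x+i(\mu+\frac12)\eta)$, $b$ is real and $|a|^2+b^2=|\sin(x+i\frac{s+1}2\eta)|^2$. This equals $|n_s(x^+)|^2$ by (\ref{nn}), which proves unitarity.

Transposition in $V_s$, followed by conjugation with $|\mu\rangle\mapsto(-1)^{s/2-\mu}|-\mu\rangle$, changes the signs of $S^z$ and $S^\pm$. It sends $\ell_s(\la)$ to $\ell_s(\bar\la)^\dagger$ and $G_s$ to $G_s^\dagger$, hence $M_s(\la)$ to $M_s(\bar\la)^\dagger$. So the entries have norm at most $1$ on both lines $\Im\la=\pm\eta/2$. Finally $M_s(\la+\pi)=\pm e^{i\pi S^z}M_s(\la)e^{-i\pi S^z}$, and the maximum principle applies.
\end{proof}

For the fundamental matrices we write $T(x)=M_1(x^+)$, $t(x)=t_1(x^+)$ and
\[
R(x)=\frac{L_1(x^+)}{\sin(x+i\eta)}=\nu(x)\,\ell_1(x^+),\qquad R(x)R(-x)=1 .
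\]
The matrix $R$ solves the Yang--Baxter equation, and the exchange relation reads
\begin{equation}\label{RTT}
L_{s,ab}(\la-y)\,M_{s,a}(\la)\,T_b(y)=T_b(y)\,M_{s,a}(\la)\,L_{s,ab}(\la-y).
\end{equation}

We use the fusion procedure in the following form, see \cite{KR,KNS}, and \cite{NT15} for the antiperiodic twist. There is a basis of weight vectors of $V_1\otimes V_s$, independent of $\la$ and smooth in $\eta$, in which the product taken in a common space $\CC^2$ is block triangular,
\begin{equation}\label{fus}
L_1(\la+\tfrac{is\eta}2)\,L_s(\la^-)\simeq
\begin{pmatrix}\sin(\la+i\frac{s-1}2\eta)L_{s+1}(\la)&*\\0&\sin(\la+i\frac{s+1}2\eta)L_{s-1}(\la-i\eta)\end{pmatrix},
\end{equation}
up to the order of the two blocks. In the same basis $G_1\otimes G_s$ is triangular with blocks $G_{s\pm1}$. Hence $\tau_s=n_s^Nt_s$ satisfies
\begin{equation}\label{rec}
\tau_1(\la+\tfrac{is\eta}2)\tau_s(\la^-)=\tau_0(\la+i\tfrac{s-1}2\eta)\tau_{s+1}(\la)+\tau_0(\la+i\tfrac{s+1}2\eta)\tau_{s-1}(\la-i\eta).
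\end{equation}
In any commutative ring in which $\tau_0$ is invertible, this three-term recursion implies
\[
\tau_s^+\tau_s^-=\tau_{s-1}\tau_{s+1}+\tau_0(\la+i\tfrac{s+1}2\eta)\,\tau_0(\la-i\tfrac{s+1}2\eta).
\]
By (\ref{nn}) this is the T-system
\begin{equation}\label{Tsys}
t_s^+t_s^-=1+Y_s,\qquad Y_s=t_{s-1}t_{s+1},\qquad s\ge1 .
\end{equation}

An {\it eigenspace} will mean a joint eigenspace of the $t(x)$ and, for a diagonal twist, of $\sum_j\sigma_j^z$. By lemma \ref{Lunit} the eigenspaces decompose $\cH$ orthogonally. Both $H$ and all the $t_s$ are scalar on each of them. An {\it eigenvector} is any unit vector of an eigenspace. We write $\langle\cdot\rangle$ for the expectation in it, and use the same letter for a transfer matrix and its eigenvalue.

Since $R(0)$ is the permutation, one has $\tr(AT(0))=A_1t(0)$ and $t(0)A_jt(0)^{-1}=A_{j+1}$ for any $2\times2$ matrix $A$. Thus, for an operator $O$ on $n\le N$ consecutive sites,
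\begin{equation}\label{inv}
\langle O\rangle=\frac{\langle\tr_{1\dots n}\big(O\,T_1(x_1)\cdots T_n(x_n)\big)\rangle}{t(x_1)\cdots t(x_n)}\bigg|_{x_1=\dots=x_n=0},
\end{equation}
where on the right $O$ acts in $n$ auxiliary spaces. The same translation property shows that $\langle\sigma^z_j\rangle$ does not depend on $j$, and vanishes for the antiperiodic twist.

\section{Conserved charges and holes}\label{sHoles}

Up to normalization, the charges per site of \cite{IMP,Ili15} are
\begin{equation}\label{X}
X_{s,N}(x)=\frac{i}{2\pi N}\,t_s(x^+)^\dagger\,t_s'(x^+),\qquad x\in\RR .
\end{equation}
Consider a sequence of eigenvectors with lengths $N\to\infty$; the twist may depend on $N$. We say that it has the {\it macrostate} $(X,m)$ if
\[
\langle\sigma^z_1\rangle\to m,\qquad X_{s,N}(x)\to X_s(x)\quad\text{for all } s\ge1,\ x\in\mathbb Q .
\]
The macrostate is {\it regular} if no function $X_s$ vanishes identically. By lemma \ref{Lunit} each $X_{s,N}(x)$ is bounded in $N$, so every sequence has a subsequence with a macrostate.

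Our analytic tool is the following form of Cauchy's formula. It involves the kernel $k(x)=1/(2\eta\cosh(\pi x/\eta))$.

\begin{lem}\label{LCauchy}
Let $w$ be meromorphic for $-\eta/4\le\Im\la\le3\eta/4$, with $w(\la+\pi)-w(\la)$ periodic of period $\pi$. Assume that its poles $\theta$ are simple, with residues $r_\theta$, and lie in $|\Im\theta|\le\eta/8$. If $|w^++w^-|\le\eps(1+|\la|)$ on the line $\Im\la=\eta/4$, then
\[
w(x^+)=-2\pi i\sum_\theta r_\theta\,k(x-\theta)+O\big(\eps(1+|x|)\big),\qquad|\Im x|\le\eta/8,
\]
with a constant depending only on $\eta$.
\end{lem}

\begin{proof}
The function $K(\la)=(\pi/\eta)/\sinh(\pi\la/\eta)$ satisfies $K(\la+i\eta)=-K(\la)$ and $K(x^+)=-2\pi i\,k(x)$. Integrate $K(x^+-\la)w(\la)$ around the strip. The two boundary lines combine into an integral of $K$ against $w^++w^-$.
\end{proof}

The zeros of $t_s$ in $|\Im\la|\le\eta/8$, counted with multiplicity, are the {\it holes of level $s$}. Let $N_s$ be their number per period $\pi$. Then $N_0=N$, and $N_s\le N$ if $t_s\not\equiv0$.

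\begin{lem}\label{Lstep}
Fix $s\ge1$ and $c,\eps>0$. The following holds as $N\to\infty$, uniformly over the eigenvectors with $N_{s-1}\ge cN$.
\begin{enumerate}
\item $t_{s-1}$ and $Y_s$ are exponentially small in $N$ for $|\Im\la|\le\eta/2-\eps$.
\item $t_s$ has no zero in $\eps\le|\Im\la|\le\eta-\eps$, and $|t_s(x^+)|-1$ is exponentially small for real $x$.
\item For $|\Im x|\le\eta/8$, up to an exponentially small error,
\begin{equation}\label{Xholes}
\frac i{2\pi}\,\frac{t_s'(x^+)}{t_s(x^+)}=\sum_{\theta}k(x-\theta),
\end{equation}
where the sum runs over all holes of level $s$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $g$ be the positive Green function of the annulus $\{|\Im\la|<\eta/2\}/\pi\mathbb Z$. By lemma \ref{Lunit}, $\ln|t_{s-1}(\la)|\le\ln s-\sum g(\la,\theta)$, the sum being over the $N_{s-1}$ holes. On compact sets $g$ is bounded below by a positive constant. Since $|t_{s+1}|\le s+2$, this gives (1). Statement (2) follows from (\ref{Tsys}) and $t_s(x^-)=\overline{t_s(x^+)}$. For (3), apply lemma \ref{LCauchy} to $w=t_s'/t_s$, for which $w^++w^-=Y_s'/(1+Y_s)$.
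\end{proof}

Put $X_0=k_\pi$, the $\pi$-periodization of $k$. By (\ref{p}), formula (\ref{Xholes}) is exact for $s=0$.

\begin{prop}\label{Pholes}
Consider a sequence with a regular macrostate, and fix $s\ge1$. For large $N$ the holes of level $s$ are real and simple. The measures $N^{-1}\sum_\theta\delta_\theta$ converge to $\rho_s(x)dx$, where $\rho_s$ is periodic, nonzero, and determined by $X_s=k*\rho_s$. Moreover
\begin{equation}\label{hs}
h_s:=\frac{\rho_s}{X_{s-1}+X_{s+1}}\in[0,1].
\end{equation}
\end{prop}

\begin{proof}
Suppose that $\liminf N_{s-1}/N>0$, which is true for $s=1$. By lemma \ref{Lstep}, every limit point $\rho_s$ of the hole measures is supported on $\RR$ and satisfies $k*\rho_s=X_s$. The Fourier transform of $k$ has no zero, so $\rho_s$ is unique. It is nonzero by regularity, so $\liminf N_s/N>0$. By induction, lemma \ref{Lstep} applies at all levels. Each $X_s$ extends to a positive analytic function on $\RR$.

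On the strip $|\Im x|\le\eta/8$ define $\Theta(x)=\frac i{2\pi N}\ln Y_s(x^+)$. By (\ref{Xholes}),
\begin{equation}\label{Theta}
\Theta'\to X_{s-1}+X_{s+1}\quad\text{uniformly.}
\end{equation}
Hence $\Re\Theta'\ge c>0$ on a fixed thinner strip, where $\Theta$ is therefore injective. For large $N$ this strip contains all holes $\theta$ of level $s$. Equation (\ref{Tsys}) at $\la=\theta^+$ gives $Y_s(\theta^+)=-1$, that is
\begin{equation}\label{quant}
N\Theta(\theta)\in\mathbb Z+\tfrac12 .
\end{equation}
On $\RR$ the function $\Im\Theta$ is exponentially small, and its vertical derivative is at least $c$. So $\Im\theta$ is exponentially small. The point $\bar\theta$ is also a hole, and $|N\Theta(\theta)-N\Theta(\bar\theta)|<1$. By (\ref{quant}) and injectivity, $\theta=\bar\theta$. The zero is simple because $Y_s'(\theta^+)\ne0$. Finally, (\ref{Theta}) and (\ref{quant}) show that the limit measure has a density bounded by $X_{s-1}+X_{s+1}$.
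\end{proof}

\section{Basic correlation functions and the linearized T-system}\label{sLin}

Introduce the operators
\begin{gather*}
\Phi(x)=\tr\big(\sigma^zT(x)\big),\\
\Omega(x,y)=\tr_{12}\big((R^{-1}\partial_xR)(x-y)\,T_1(x)T_2(y)\big),\\
\tilde\Omega(x,y)=\tr_{12}\big((R^{-1}\partial_\eta R)(x-y)\,T_1(x)T_2(y)\big).
\end{gather*}
By (\ref{RTT}) and $R(x)R(-x)=1$, the operator $\Omega$ is symmetric and $\tilde\Omega$ is antisymmetric in $(x,y)$. The basic correlation functions are
\begin{equation}\label{basic}
\varphi(x)=\frac{\langle\Phi(x)\rangle}{t(x)},\qquad
\omega(x,y)=\frac{\langle\Omega(x,y)\rangle}{t(x)t(y)},\qquad
\tilde\omega(x,y)=\frac{\langle\tilde\Omega(x,y)\rangle}{t(x)t(y)} .
\end{equation}
They are $\pi$-periodic in each variable.

We extend them to all fusion levels. Regard $\ell_s(\xi)$ as a function of $\xi$ and $\eta$, and consider
\[
\delta_0\ell_s=-2i\,\ell_sS^z,\qquad\delta_1=\partial_\xi,\qquad\delta_2=\xi\partial_\xi+\eta\partial_\eta ,
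\]
where $\delta_0$ annihilates scalars. All three commute with shifts of $\xi$ by multiples of $i\eta/2$. For $\delta=\delta_j$ and real $y$, put
\begin{equation}\label{tdot}
\dot t_s(\la)=\frac i{t(y)}\Big\langle\tr_{ab}\big((\ell_s^{-1}\delta\ell_s)_{ab}(\la-y)\,M_{s,a}(\la)T_b(y)\big)\Big\rangle,
\qquad f^{(j)}_{s,N}(x)=\frac{\dot t_s(x^+)}{t_s(x^+)} .
\end{equation}
The poles of $L_s(\xi)^{-1}$ lie on $\Im\xi=-s\eta/2$ and $\Im\xi=(s+2)\eta/2$. So for $s\ge1$ the function $\dot t_s$ is holomorphic in $-\eta/2<\Im\la<3\eta/2$. Level $s=1$ gives back (\ref{basic}):
\begin{equation}\label{dict}
\begin{gathered}
\varphi=f^{(0)}_{1,N},\qquad \omega=(\partial_x\ln\nu)(x-y)-if^{(1)}_{1,N},\\
\tilde\omega=(\partial_\eta\ln\nu)(x-y)-\frac i\eta\big(f^{(2)}_{1,N}-(x-y)f^{(1)}_{1,N}\big).
\end{gathered}
\end{equation}

We shall use the following {\it Leibniz rule}. Let $\mathbf R$ be a product of R-matrices which, by (\ref{RTT}), exchange one after another neighbouring factors of a product $\mathbf M$ of monodromy matrices. By cyclicity of the trace, $\tr(\mathbf R^{-1}\delta\mathbf R\;\mathbf M)$ is a sum with one term for each exchange. In this term the monodromy matrices stand in the order reached just before the exchange. The two exchanged ones are traced against their $R^{-1}\delta R$, and the others become transfer matrices.

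\begin{lem}\label{Llin}
For every eigenvector with $t(y)\ne0$, for $j=0,1,2$ and $s\ge1$,
\begin{equation}\label{linT}
\dot t_s^+t_s^-+t_s^+\dot t_s^-=\dot t_{s-1}t_{s+1}+t_{s-1}\dot t_{s+1}.
\end{equation}
Moreover
\begin{equation}\label{normN}
f^{(0)}_{1,N}(0)=\langle\sigma_1^z\rangle,\qquad f^{(1)}_{1,N}(0)=\frac iN\frac{t'(y)}{t(y)},\qquad f^{(2)}_{1,N}(y)=0 .
\end{equation}
\end{lem}

\begin{proof}
Define $\dot\tau_s$ as in (\ref{tdot}), with $L_s$ and $n_s^NM_s$ in place of $\ell_s$ and $M_s$. Apply the same definition to the product $\mathbf L$ on the left of (\ref{fus}) and to its monodromy matrix $\mathbf M$. By the Leibniz rule, the result is the first variation of the left side of (\ref{rec}) under $\tau\mapsto\tau+\eps\dot\tau$.

Now compute in the triangular basis. If the change of basis is $Q(\eta)$ and $A=(\delta Q)Q^{-1}$, its variation contributes
\[
\tr\big((\mathbf L^{-1}A\mathbf L-A)\,\mathbf M\,T_b(y)\big)=[t(y),\tr(A\mathbf M)],
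\]
whose expectation is zero. The two diagonal blocks contribute the first variation of the right side of (\ref{rec}). Hence $\tau_s+\eps\dot\tau_s$ satisfies (\ref{rec}) over $\CC[\eps]/(\eps^2)$, and so it satisfies the bilinear relation as well. Dividing by $n_s(\la)^N(1+i\eps\,\delta\ln n_s(\la-y))$ and using (\ref{nn}), we obtain (\ref{linT}).

The first identity in (\ref{normN}) is (\ref{inv}). The third holds because $\ell_1(i\eta/2)=iR(0)$ does not depend on $\eta$. For the second, $\tr(AT(0))=A_1t(0)$ shows that at $y=0$ the trace in (\ref{tdot}) differentiates the Lax operator of the first site. By translation invariance $\dot t_1=it_1'/N$. It remains to exchange $x$ and $y$, using that $\omega$ is symmetric and $\partial_x\ln\nu$ is even.
\end{proof}

\begin{prop}\label{Plin}
Consider a sequence with a regular macrostate $(X,m)$, and fix $y\in\RR$. The functions $f^{(j)}_{s,N}$ converge locally uniformly on $\RR$. Their limits are the unique continuous functions bounded by $C(s+1)^2(1+|x|)$, for some $C$, which satisfy
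\begin{equation}\label{TBA}
f_s=k*\big[h_s\,(f_{s-1}+f_{s+1})\big],\qquad s\ge1,
\end{equation}
and the following conditions, where $p$ is given by (\ref{p}):
\begin{equation}\label{bc}
\begin{aligned}
f_0^{(0)}&=0,& f_1^{(0)}(0)&=m,\\
f_0^{(1)}&=p'(x-y),& f_1^{(1)}(0)&=2\pi X_1(y),\\
f_0^{(2)}&=(x-y)p'(x-y)+\eta\,\partial_\eta p(x-y),\qquad& f_1^{(2)}(y)&=0,
\end{aligned}
\end{equation}
and $f_s^{(0)}$, $f_s^{(1)}$, $f_s^{(2)}-xf_s^{(1)}$ are $\pi$-periodic. Furthermore $\varphi$, $\omega$ and $\tilde\omega$ converge uniformly on a complex neighbourhood of the origin.
\end{prop}

\begin{proof}
{\it The limit equations.} For real $x$, the explicit entries of $\ell_s$ give $\|\delta\ell_s(x^+)\|\le C(s+1)(1+|x|)$ with $C$ independent of $s$. By unitarity and lemma \ref{Lstep},
\begin{equation}\label{apriori}
|f_{s,N}(x)|\le C(s+1)^2(1+|x|)
\end{equation}
for $N$ larger than some $N(s)$. All estimates below are uniform for $y$ in a compact set.

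Let $w=\dot t_s/t_s$. By (\ref{linT}),
\begin{equation}\label{wsum}
w^++w^-=\frac{\dot t_{s-1}t_{s+1}+t_{s-1}\dot t_{s+1}}{1+Y_s}.
\end{equation}
On $\Im\la=\eta/4$, lemma \ref{Lunit} gives $\dot t_{s\pm1}=O(1+|\la|)$ uniformly in $N$, while $t_{s-1}$ and $t_{s+1}$ are both exponentially small. So lemma \ref{LCauchy} applies with an exponentially small $\eps$.

Let $\theta$ be a hole of level $s$. Evaluate (\ref{linT}) and the derivative of (\ref{Tsys}) at $\theta^+$. Their quotient gives the residue
\[
r_\theta=\frac{\dot t_s(\theta)}{t_s'(\theta)}=\frac{f_{s-1,N}(\theta)+f_{s+1,N}(\theta)}{-2\pi iN\,\Theta'(\theta)} .
\]
Therefore, for $|\Im x|\le\eta/8$,
\begin{equation}\label{fN}
f_{s,N}(x)=\frac1N\sum_\theta k(x-\theta)\,\frac{f_{s-1,N}(\theta)+f_{s+1,N}(\theta)}{\Theta'(\theta)}+o(1)(1+|x|).
\end{equation}
The holes are real, so (\ref{apriori}) bounds the right side. Thus the $f_{s,N}$ form a normal family on this strip. By proposition \ref{Pholes} and (\ref{Theta}), every limit point satisfies (\ref{TBA}). The conditions (\ref{bc}) follow from (\ref{p}) and (\ref{normN}). The periodicity conditions hold for each $N$.

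{\it Uniqueness.} Treat $j=0,1$ first and then $j=2$. In each case the real or imaginary part $f_s$ of the difference of two solutions is periodic and solves (\ref{TBA}). It has $f_0=0$ and $\|f_s\|_\infty\le C(s+1)^2$, and $f_1$ vanishes at some point.

The operator $K_sg=k*(h_sg)$ is positive on continuous periodic functions, with norm at most $\frac12$. Put $A_0=0$ and $A_s=(1-K_sA_{s-1})^{-1}K_s$. By induction $A_s$ is positive, $\|A_s\|\le s/(s+1)$, and $f_s=A_sf_{s+1}$. Also $A_s=K_s(1+A_{s-1}A_s)$, so for $g\ge0$
\begin{equation}\label{Harnack}
\min A_sg\ge\gamma\max A_sg,\qquad \gamma=\min k_\pi/\max k_\pi>0 .
\end{equation}
If $u>0$, then $A_su>0$ because $h_s\neq0$. If $a\le f/u\le b$, then $a\le A_sf/A_su\le b$. Applying (\ref{Harnack}) to $f-au$ and to $u$ gives
\[
\osc(A_sf/A_su)\le(1-\gamma^2)\osc(f/u).
\]
For $s\le r$ take $u_s=A_s\cdots A_r1$, so that $0<u_s\le1$. The range of $f_s/u_s$ contains that of $f_1/u_1$, hence contains $0$. Therefore
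\[
\|f_s\|_\infty\le\osc(f_s/u_s)\le2(1-\gamma^2)^{r+1-s}\|f_{r+1}\|_\infty .
\]
The right side tends to zero as $r\to\infty$, so $f_s=0$.

{\it Complex arguments.} By (\ref{dict}), (\ref{fN}) and periodicity, $\varphi$, $\omega$ and $\tilde\omega$ are bounded uniformly in $N$ for $|\Im x|\le\eta/8$ and real $y$. By symmetry, the same holds with $x$ and $y$ exchanged. So the coefficient of $e^{2i(ax+by)}$ in $\omega$ or $\tilde\omega$ is at most $Ce^{-\eta\max(|a|,|b|)/4}$. These functions are thus uniformly bounded for $|\Im x|,|\Im y|\le\eta/32$. Vitali's theorem concludes the proof.
\end{proof}

\section{Generalized thermalization}\label{sMain}

Let $P$ be the orthogonal projector on an eigenspace. We do not assume that it has rank one. We therefore introduce the following operators on its range:
\begin{equation}\label{compr}
\varphi_i=\frac{P\Phi(x_i)P}{t(x_i)},\qquad
\omega_{ij}=\frac{P\Omega(x_i,x_j)P}{t(x_i)t(x_j)},\qquad
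\tilde\omega_{ij}=\frac{P\tilde\Omega(x_i,x_j)P}{t(x_i)t(x_j)} .
\end{equation}
Let $\FF$ be the field of rational functions of $e^{ix_1},\dots,e^{ix_n}$. General correlation functions reduce to the basic ones as follows.

\begin{prop}\label{Pfact}
For every neutral operator $O$ on $n$ sites there is a polynomial $F_O$ in noncommuting variables, with coefficients in $\FF$, such that
\begin{equation}\label{fact}
\frac{P\,\tr_{1\dots n}\big(O\,T_1(x_1)\cdots T_n(x_n)\big)P}{t(x_1)\cdots t(x_n)}=F_O\big(\varphi_i,\omega_{ij},\tilde\omega_{ij}\big).
\end{equation}
It depends only on $O$ and $\eta$, and not on the length, the twist or the eigenspace.
\end{prop}

Section \ref{sProof} proves this, and obtains $F_O$ by finite-dimensional linear algebra. We can now state the main result.

\begin{thm}\label{T1}
Let $\Delta>1$. Consider any sequence of eigenvectors of the chain (\ref{H}), with diagonal or antiperiodic twists, which has a regular macrostate $(X,m)$. For every neutral operator $O$ on $n$ consecutive sites, the limit
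\[
\langle O\rangle_{X,m}=\lim_{N\to\infty}\langle O\rangle
\]
exists and depends only on $(X,m)$. It is the value at $x_1=\dots=x_n=0$ of
\[
F_O\big(\varphi(x_i),\omega(x_i,x_j),\tilde\omega(x_i,x_j)\big),
\]
where the three functions are obtained through (\ref{dict}) from the solution of (\ref{TBA}) and (\ref{bc}). The singularity at the origin is removable.
\end{thm}

\begin{proof}
The macrostate is unchanged if each eigenvector is replaced by another unit vector of the same eigenspace. So proposition \ref{Plin} holds for all such choices, with the same limit. The norm of an operator is at most twice its numerical radius. Hence the operators (\ref{compr}) differ from the limiting scalars by $o(1)$ in norm, uniformly on a fixed complex neighbourhood of the origin.

By lemma \ref{Lstep}, the expectation $D_N(x_1,\dots,x_n)$ of the left side of (\ref{fact}) is holomorphic in this neighbourhood. Choose a complex line through the origin on which the denominators of $F_O$ do not vanish identically. On this line choose a small circle around the origin which avoids their zeros. By (\ref{fact}), $D_N$ converges uniformly on the circle, and on its small translates. The mean value property gives convergence near the origin to a holomorphic function. Finally $D_N(0)=\langle O\rangle$ by (\ref{inv}).
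\end{proof}

\begin{rmk}
For a diagonal twist, operators which change the total spin have zero expectation. The theorem then gives the limit of the whole reduced density matrix. As an example, expanding $R$ to first order in $x$ gives
\[
\langle\sigma^z_1\sigma^z_2\rangle=1+2i\big(\coth\eta\;\omega(0,0)+\partial_x\tilde\omega(0,0)\big).
\]
\end{rmk}

Any average over eigenvectors whose charges approach $(X,m)$ has the limit $\langle\cdot\rangle_{X,m}$. This state is thus the complete GGE of \cite{Ili15}, in its microcanonical form. We now show that it is reached after a quench.

Let $\varrho$ be any density matrix on $d$ sites, pure or mixed. The initial state is $\varrho_N=\varrho^{\otimes\lfloor N/d\rfloor}\otimes\varrho_N'$, where $\varrho_N'$ is an arbitrary state of the remaining sites. Its {\it diagonal ensemble} is $\bar\varrho_N=\sum_PP\varrho_NP$, summed over the eigenspaces. For real $x,y$ define a map on the operators of $V_s$ by
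\[
\cE_{x,y}(B)=\tr_{1\dots d}\big(U_s(x)(B\otimes\varrho)U_s(y)^\dagger\big),\qquad U_s(x)=\ell_{s,d}(x^+)\cdots\ell_{s,1}(x^+).
\]

\begin{thm}\label{T2}
Let $\Delta>1$ and let $O$ be a neutral local operator.
\begin{enumerate}
\item For each $s\ge1$ and $x\in\RR$, the map $\cE_{x,x}$ fixes a unique density matrix $B_s(x)$. Put
\begin{equation}\label{Xq}
X_s(x)=\frac i{2\pi d}\tr\big((B_s(x)\otimes\varrho)\,U_s(x)^\dagger U_s'(x)\big).
\end{equation}
Put $m=d^{-1}\tr(\varrho\sum_j\sigma_j^z)$ for diagonal twists and $m=0$ for the antiperiodic twist. Then $(X,m)$ is a regular macrostate.
\item As $N\to\infty$,
\[
\sum_P\tr(\varrho_NP)\,\big\|POP-\langle O\rangle_{X,m}P\big\|\to0 .
\]
In particular $\tr(\bar\varrho_NO)\to\langle O\rangle_{X,m}$.
\item For a diagonal twist with $\kappa$ outside a countable set, which depends only on $\Delta$,
\[
\lim_{\substack{N\to\infty\\ N\ \mathrm{prime}}}\ \lim_{u\to\infty}\frac1u\int_0^u\tr\big(e^{-ivH}\varrho_Ne^{ivH}O\big)\,dv=\langle O\rangle_{X,m}.
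\]
\end{enumerate}
\end{thm}

\begin{proof}
Give the eigenspace $P$ the probability $\tr(\varrho_NP)$. We show by induction on $s$ that, for some $c_s>0$, we have $N_s\ge c_sN$ with probability tending to $1$, for every choice of the twists and of $\varrho_N'$. This is clear for $s=0$. Assume it for $s-1$. Then $|t_s(x^+)|\to1$ in probability by lemma \ref{Lstep}, and $|t_s(x^+)|\le s+1$.

Expanding the two auxiliary traces gives
\begin{equation}\label{channel}
\tr\big(\varrho_N\,t_s(y^+)^\dagger t_s(x^+)\big)=\Tr\big(\cE'_{x,y}\,\cE_{x,y}^{\lfloor N/d\rfloor}\big).
\end{equation}
Here $\Tr$ is the trace of a linear map on $\operatorname{End}V_s$, and $\cE'$ accounts for the remaining sites and the twist. For $x=y$ both maps are completely positive and trace preserving. Taking $G=1$ and $N=rd$, we find $\Tr\cE_{x,x}^r\to1$. All eigenvalues of $\cE_{x,x}$ have modulus at most $1$. It follows that $1$ is a simple eigenvalue and that the others have smaller modulus. This defines $B_s(x)$.

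By first order perturbation theory, the leading eigenvalue of $\cE_{x+a,x+b}$ is
\[
1-2\pi id\,X_s(x)(a-b)+O(a^2+b^2).
\]
Thus (\ref{channel}) at $(x+a/N,\,x+b/N)$ tends to $e^{-2\pi iX_s(x)(a-b)}$. Consequently, for every real $a$,
\[
t_s(x^++a/N)-e^{-2\pi iX_s(x)a}\,t_s(x^+)\to0
\]
in mean square. Unitarity gives $\|t_s''(x^+)\|\le C_sN^2$. We apply Taylor's formula and then let $a\to0$. This yields $X_{s,N}(x)\to X_s(x)$ in probability.

The map $\cE_{x,x}$ depends rationally on $e^{ix}$, and hence so does $B_s(x)$. By (\ref{Xq}), the function $X_s(x)+\frac i{2\pi}\partial_x\ln n_s(x^+)$ is rational in $e^{ix}$. The second term is not, since it has infinitely many poles per period (appendix \ref{App}). Hence $X_s\not\equiv0$. By (\ref{Xholes}), $N_s\ge c_sN$ with probability tending to $1$. This completes the induction.

For a diagonal twist the magnetization converges to $m$ by the law of large numbers. For the antiperiodic twist it is zero. A diagonal argument now gives sets of eigenspaces, of probability tending to $1$, such that every sequence chosen from them has the macrostate $(X,m)$. This proves (1), and theorem \ref{T1} gives (2).

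For (3) it suffices to show that $H$ has simple spectrum in each sector of fixed total spin, since the time average then equals $\tr(\bar\varrho_NO)$. Up to a diagonal similarity,
\[
H=\sum_j\big(2z\,\sigma_j^+\sigma_{j+1}^-+2z^{-1}\sigma_j^-\sigma_{j+1}^++\Delta\sigma_j^z\sigma_{j+1}^z\big),\qquad z=e^{\pm i\kappa/N},
\]
with periodic indices. As $z\to\infty$, the matrix $H/2z$ tends to the free fermion operator $\sum_j\sigma^+_j\sigma^-_{j+1}$. With $r$ particles its eigenvalues are, up to a common phase, the sums of $r$ distinct $N$-th roots of unity. For prime $N$ these sums are distinct, because $1+\zeta+\dots+\zeta^{N-1}$ is irreducible over $\mathbb Q$. (This use of prime lengths is taken from \cite{ST}.) The discriminant of $H$ in each sector is thus a nonzero Laurent polynomial in $z$, and has finitely many zeros.
\end{proof}

\begin{rmk}
Regularity excludes the states with $o(N)$ holes at some level, such as the antiferromagnetic ground state. By theorem \ref{T2} these states play no role in a quench from a periodic product state. Taking $\varrho$ proportional to the identity shows that, at each level, they form a vanishing fraction of the spectrum.
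\end{rmk}

\section{Proof of the factorization formula (\ref{fact})}\label{sProof}

We argue by induction on $n$, the case $n=0$ being trivial. Let $\cO_n$ be the space of neutral operators on $n$ sites with entries in $\FF$. Write $[O]=\tr_{1\dots n}(O\,T_1(x_1)\cdots T_n(x_n))$ and $R_{ij}=R_{ij}(x_i-x_j)$.

\subsection{Operators which reduce to fewer sites}
Put $A_j=R_{1j}\cdots R_{j-1,j}$ and $B_j=R_{jn}\cdots R_{j,j+1}$. By (\ref{RTT}) they move $T_j$ to the far left and to the far right. If $Z$ is neutral and acts trivially on the site $j$, then
\[
[A_j^{-1}ZA_j]=t(x_j)[Z]',\qquad [B_j^{-1}ZB_j]=[Z]'\,t(x_j),
\]
where $[Z]'$ is formed with the other $n-1$ sites. Let $\cN_n\subset\cO_n$ be the span of all the operators $A_j^{-1}ZA_j$ and $B_j^{-1}ZB_j$. By the induction hypothesis, (\ref{fact}) holds on $\cN_n$.

For $S\subset\{1,\dots,n\}$, call $I\subset S$ {\it admissible} if each initial segment of $S$ contains at least as many elements of $S\setminus I$ as of $I$. Let $b_n$ be the number of admissible subsets of $\{1,\dots,n\}$.

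\begin{lem}\label{Ldim}
$\dim_\FF\cO_n/\cN_n\le b_n$.
\end{lem}

\begin{proof}
Conjugate by $\prod_je^{ix_j\sigma^z_j/2}$ and let $\Im(x_i-x_j)\to+\infty$ for all $i<j$. Up to a scalar,
\[
R_{ij}\to e^{\eta(1+\sigma_i^z\sigma_j^z)/2}+2\sinh\eta\;\sigma_i^-\sigma_j^+ .
\]
Ranks cannot increase in a limit, so it suffices to bound the dimension of the quotient for these limiting matrices.

Expand operators in words in the letters $1,\sigma^z,\sigma^+,\sigma^-$, of weights $0,0,1,-1$. The partial sums of the weights are the {\it heights} of a word, and their sum is its {\it area}. Take $Z=U\otimes1\otimes V$, where $U$ acts on the sites before $j$ and has weight $r$, and $V$ has weight $-r$. The limiting $A_j$ and $B_j$ are triangular in the site $j$, and we get
\begin{align}
A_j^{-1}ZA_j&=U\otimes e^{-r\eta\sigma^z}\otimes V+U'\otimes\sigma^+\otimes V,\label{relA}\\
B_j^{-1}ZB_j&=U\otimes e^{r\eta\sigma^z}\otimes V+U\otimes\sigma^-\otimes V'.\label{relB}
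\end{align}
If $U$ and $V$ are words, the words in $U'$ arise from $U$ by lowering the weight at one site. Those in $V'$ arise from $V$ by raising the weight at one site. So the last terms have smaller area than $Z$.

For $r=0$ we have $V'=D\,[E,V]$. Here $D$ is an invertible function of the total spin of the sites after $j$, and $E$ is the raising generator of $U_q(\mathfrak{sl}_2)$, $q=e^\eta$, on these sites. Since $q$ is not a root of unity, their space splits into $E$-strings symmetric about weight zero, as it does for $\mathfrak{sl}_2$. Hence $V\mapsto V'$ maps the operators of weight $0$ onto those of weight $1$.

Consider a neutral word whose height first becomes negative at the site $j$. It has the form $U\otimes\sigma^-\otimes V'$ with $r=0$. By (\ref{relA}) and (\ref{relB}) it is congruent to $U'\otimes\sigma^+\otimes V$. This vanishes if $j=1$, and otherwise consists of words which become negative before $j$. By induction on $j$, every word with a negative height is zero in the quotient.

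For $r\ne0$ the matrices $e^{\pm r\eta\sigma^z}$ span the diagonal matrices. So a word with a diagonal letter at nonzero height reduces to words of smaller area. By (\ref{relA}), so does a word with the letter $1$ at height zero. The quotient is therefore spanned by the words with nonnegative heights whose only diagonal letters are $\sigma^z$ at height zero. Such a word is determined by the positions of its letters $\sigma^-$, since the parenthesis rule locates the matching letters $\sigma^+$. These positions form an admissible set.
\end{proof}

\subsection{Closed forms}
Let $I\subset S$ be admissible and $J=S\setminus I$. Take anticommuting variables $e_j$, $j\in J$, and consider forms with coefficients in $\operatorname{End}\cH$. The differential is the graded commutator with $\sum_{j\in J}e_j\,t(x_j)$. The forms
\[
\alpha_i=\sum_{j\in J}e_j\,\Omega(x_j,x_i)\quad(i\in I),\qquad
\beta=\sum_{\substack{j,l\in J\\ j<l}}e_je_l\,\tilde\Omega(x_j,x_l),\qquad
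\chi=\sum_{j\in J}e_j\,\Phi(x_j)
\]
are closed. For $\chi$, this is the first order in $\eps$ of the commutativity of the operators $\tr(e^{\eps\sigma^z}T(x))$. For the others, apply the Leibniz rule to both sides of $R_{12}R_{13}R_{23}=R_{23}R_{13}R_{12}$. The derivations $\partial_{x_3}$ and $\partial_\eta$ give respectively
\begin{gather*}
[t(x_1),\Omega(x_2,x_3)]-[t(x_2),\Omega(x_1,x_3)]=0,\\
[t(x_1),\tilde\Omega(x_2,x_3)]-[t(x_2),\tilde\Omega(x_1,x_3)]+[t(x_3),\tilde\Omega(x_1,x_2)]=0 .
\end{gather*}

\begin{lem}\label{Lcup}
If $\alpha$ and $\alpha'$ are exterior products of these forms, then $P\alpha\alpha'P=(P\alpha P)(P\alpha'P)$.
\end{lem}

\begin{proof}
Products of closed forms are closed. Let $P'\ne P$ be the projector on another eigenspace. If the two eigenspaces differ only by their total spin, then $P\alpha P'=0$. Otherwise let $\Lambda\neq\Lambda'$ be their eigenvalues of $t$. For generic $x_j$ the form $v=\sum_je_j(\Lambda(x_j)-\Lambda'(x_j))$ is nonzero. Closedness gives $v\,P\alpha P'=0$ and $v\,P'\alpha'P=0$. Both blocks are therefore divisible by $v$, and their product vanishes.
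\end{proof}

Write $|J|-|I|=2a+\epsilon$ with $\epsilon\in\{0,1\}$. Let $W_{S,I}$ be the coefficient of $\prod_{j\in J}e_j$ in $(\prod_{i\in I}\alpha_i)\,\beta^a\chi^\epsilon$, where products are taken in increasing order. Each of its terms contains every $T(x_i)$, $i\in S$, exactly once. By lemma \ref{Lcup},
\begin{equation}\label{wSI}
\frac{PW_{S,I}P}{\prod_{i\in S}t(x_i)}=w_{S,I}(\varphi_i,\omega_{ij},\tilde\omega_{ij}),
\end{equation}
where $w_{S,I}$ is the same exterior product formed with the operators (\ref{compr}). Each monomial of $w_{S,I}$ has one factor $\varphi_i$ if $|S|$ is odd, and none otherwise.

For $S=\{1,\dots,n\}$, reordering by (\ref{RTT}) gives $W_{S,I}=[O_I]$, with $O_I\in\cO_n$ independent of the chain. We claim that the $b_n$ operators $O_I$ are linearly independent modulo $\cN_n$. By lemma \ref{Ldim} they then span $\cO_n/\cN_n$. This proves proposition \ref{Pfact}, with $F_O$ a linear combination of the $w_{S,I}$. We include this last property in the induction hypothesis.

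Note first that the $w_{S,I}$ are linearly independent as polynomials in commuting variables $\varphi_i$, $\omega_{ij}=\omega_{ji}$ and $\tilde\omega_{ij}$, $i<j$. Different sets $S$ give different monomials. Given $I\subset S$, match each $i\in I$ with an earlier element of $J$ by the parenthesis rule. Some monomial of $w_{S,I}$ has exactly these pairs as its $\omega$-factors. It can occur in $w_{S,I'}$ only if $I'$ consists of one element of each pair. For $I'\ne I$ this forces $\sum_{i\in I'}i<\sum_{i\in I}i$. The system is therefore triangular.

\subsection{Independence}
To prove the claim we test on a special sequence of eigenvectors.

\begin{lem}\label{Lone}
There are eigenvectors with $G=1$ and $N\to\infty$, and a real $\theta$, such that for real $x_i$, in operator norm on their eigenspaces,
\[
\omega_{ij}\to g(x_i-x_j),\qquad\tilde\omega_{ij}\to\tilde g(x_i-x_j),\qquad N\varphi_i\to\frac{k_\pi(x_i-\theta)}{k_\pi(\theta)},
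\]
where $g=\partial_x\ln\nu$ and $\tilde g=\partial_\eta\ln\nu$.
\end{lem}

\begin{proof}
Take $N$ odd and work in the sector $\sum_j\sigma^z_j=1$. Let the anisotropy parameter increase from $\eta$ to $\infty$. The number $\max_\RR|\ell_0|$ is continuous in this parameter, is smaller than $1$ by the maximum principle, and tends to $0$. So for large $N$ the operator $t(x)^\dagger t(x)=1+t_0(x)t_2(x)$ remains invertible for all real $x$. The winding numbers of the eigenvalues $t(x)$, $0\le x\le\pi$, are therefore preserved.

In the limit, $t(x)$ becomes a constant multiple of the shift operator times $e^{-ixQ}$, where $Q$ counts the pairs of equal neighbouring spins. The sector contains configurations with $Q=1$. By the argument principle, at the original $\eta$ some eigenvalue $t_1$ has exactly one zero $\theta_N$ per period in $|\Im\la|\le\eta/2$. It is real, because the set of zeros is invariant under conjugation. Pass to a subsequence with $\theta_N\to\theta$.

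For $s=1$ the right side of (\ref{wsum}) is exponentially small for every eigenvector, since both terms contain the factor $t_0$. Apply lemma \ref{LCauchy}. Up to exponentially small errors, $f^{(j)}_{1,N}(x)=c_jk_\pi(x-\theta_N)$ for $j=0,1$. By (\ref{normN}) and (\ref{Xholes}) we get $Nc_0\to1/k_\pi(\theta)$ and $c_1=O(1/N)$. For $j=2$, the residues at consecutive points of $\theta_N+\pi\mathbb Z$ differ by $\pi$ times the residue for $j=1$. Hence $f^{(2)}_{1,N}(x)=c_2k_\pi(x-\theta_N)+O(1/N)$ for bounded $x$, and (\ref{normN}) gives $c_2=O(1/N)$. These estimates are uniform over the unit vectors of the eigenspace. The lemma follows from (\ref{dict}).
\end{proof}

\begin{lem}\label{Ltrans}
Consider products of factors $g(x_i-x_j)$, $\tilde g(x_i-x_j)$ with $i<j$, and $k_\pi(x_i-\theta)$, in which no index occurs twice. These products are linearly independent over $\FF$.
\end{lem}

\begin{proof}
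We use induction on the largest number of factors in a relation. Suppose that the pair $(i,j)$ occurs, and write the relation as
\[
a\,g(x_i-x_j)+\tilde a\,\tilde g(x_i-x_j)+c=0,
\]
where $c$ collects the products without this pair. Fix generic values of all variables except $x_i$. Then $a$ and $\tilde a$ are rational in $e^{ix_i}$. For large integers $r$, the functions $a,\tilde a,c$ are regular at $x_i=x_j+ir\eta$. By (\ref{poles}), taking the residue there gives $a=ir\,\tilde a$. If $\tilde a\not\equiv0$, then $a/\tilde a$ is a rational function of $e^{ix_i}$ which grows linearly in $r$ along a geometric sequence. This is impossible, so $a=\tilde a=0$. These are relations with fewer factors. A factor $k_\pi(x_i-\theta)$ is treated in the same way, using its poles $x_i=\theta+i(r+\frac12)\eta$.
\end{proof}

Suppose now that $\sum_Ic_IO_I\in\cN_n$ with $c_I\in\FF$. By (\ref{wSI}) and the induction hypothesis, there is an identity
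\[
\sum_{S,I}c_{S,I}\,w_{S,I}=0,\qquad c_{S,I}\in\FF,\qquad c_{\{1,\dots,n\},I}=c_I,
\]
valid on every eigenspace of every chain. Evaluate it on the sequence of lemma \ref{Lone}. In the limit the terms with odd $|S|$ disappear. Lemma \ref{Ltrans} and the independence of the commutative polynomials $w_{S,I}$ give $c_{S,I}=0$ for even $|S|$. Multiply the remaining identity by $N$ and pass to the limit again. This gives $c_{S,I}=0$ for odd $|S|$. The claim follows, and proposition \ref{Pfact} is proved. \qed

\section{Connection with the Bethe ansatz and the fermionic basis}\label{sConn}

\subsection{Connection with the string hypothesis}
Put $\rho_s^{\rm p}=X_{s-1}+X_{s+1}-\rho_s$, and let $\rho_0$ be the $\pi$-periodic delta function. Proposition \ref{Pholes} says that $\rho_s^{\rm p}\ge0$ and
\[
\rho^{\rm p}_s+\rho_s=k*(\rho_{s-1}+\rho_{s+1}).
\]
These are the Bethe--Takahashi equations \cite{Tak} for the densities of strings and holes. The relation $X_s=k*\rho_s$ is the string-charge duality of \cite{Ili15,Ili16}. In terms of $f_{s-1}+f_{s+1}$, the system (\ref{TBA}) takes the decoupled form used in the conjecture of \cite{MP}. The function $\omega$ also generates the mean values of the generalized currents \cite{Poz20}.

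The passage from a T-system to integral equations goes back to \cite{KP}, where the analyticity properties are an input. Here they are proved for every sequence with a regular macrostate. Inversion identities for the charges appear in \cite{IMP}. The computation of charges in product states by a finite transfer map is due to \cite{FE,Ili15}.

\subsection{Connection with the inhomogeneous T-Q equation}
For the antiperiodic twist, the spectrum is described by a T-Q equation with an inhomogeneous term \cite{CYSW,NT15}, as on the segment \cite{ABGP}. The twist does not appear in (\ref{Tsys}) or in the bounds of lemma \ref{Lunit}. This is why theorem \ref{T1} holds with the same limit for all twists. Thus, in every regular macrostate, the inhomogeneous term has no effect on the neutral local correlation functions in the thermodynamic limit.

\subsection{Connection with the fermionic basis}
The factorization of correlation functions was discovered in \cite{BK}. It was explained by the fermionic basis of \cite{BJMST} and the determinant formula of \cite{JMS}, which involve a disorder parameter. The reduction to three functions when this parameter vanishes was conjectured in \cite{BGKS}; for operators invariant under spin reversal see \cite{JMS,BG}. Factorization was applied to excited states of the finite chain in \cite{Poz17}.

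Proposition \ref{Pfact} is a statement of this kind. We proved it directly because we need it for all neutral operators, for degenerate eigenspaces and for the antiperiodic twist. The use of closed forms is inspired by the classical theory of \cite{NS}. Lemma \ref{Lcup} is an algebraic version of the factorization of the $T\bar T$ operator \cite{Zam}.

\section{Conclusion}\label{sCon}

For $\Delta>1$, the higher spin charges and the magnetization determine the neutral local correlation functions of every sequence of eigenvectors with a regular macrostate. This holds for the closed chain with and without $U(1)$ symmetry. As a consequence, the complete GGE describes the diagonal ensemble after any quench from a periodic product state.

\vspace{0.1cm}

Several questions are not settled here. In theorem \ref{T2} the time average is taken before the thermodynamic limit, and its identification with the diagonal ensemble is proved only for prime lengths and generic diagonal twists. We do not treat non-regular macrostates, nor operators that change the spin in the antiperiodic chain. The range $|\Delta|\le1$ needs new estimates, because the rapidity line is no longer compact.

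\vspace{0.1cm}

The chain on the segment also remains open. The double row transfer matrices satisfy a T-system as well, and we expect section \ref{sHoles} to extend to them. However, they generate only the flows that are even under reflection, so section \ref{sProof} does not apply to bulk operators as it stands.

\appendix

\section{Functions}\label{App}

The normalization of the Lax operator is
\begin{equation}\label{ns}
n_s(\la)=\frac12\exp\Big(\frac{(s+1)\eta}2-\sum_{r\ge1}\frac{e^{-r(s+1)\eta}\cos2r\la}{r\cosh r\eta}\Big).
\end{equation}
It is even, $\pi$-periodic and positive on $\RR$. It is holomorphic and has no zero for $|\Im\la|<(s+2)\eta/2$. Comparing Fourier series gives
\begin{equation}\label{nn}
n_s^+n_s^-=\sin\big(\la+i\tfrac{s+1}2\eta\big)\sin\big(\la-i\tfrac{s+1}2\eta\big)=n_{s-1}n_{s+1},
\end{equation}
where the second equality is for $s\ge1$. In particular $n_1(i\eta/2)=\sinh\eta$. The first equality continues $n_s$ meromorphically. It shows that $n_s(x^+)$ has alternately simple zeros and simple poles at $x=i(\frac{s+1}2+r)\eta$, $r=0,1,2,\dots$

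The function $\nu(x)=n_1(x^+)/\sin(x+i\eta)$ satisfies $\nu(x)\nu(-x)=-1$. Near $x=ir\eta$, $r\ge1$, it equals $(x-ir\eta)^{(-1)^{r+1}}$ times a regular nonzero function of $x$ and $\eta$. Hence
\begin{equation}\label{poles}
\operatorname*{Res}_{x=ir\eta}\partial_x\ln\nu=(-1)^{r+1},\qquad
\operatorname*{Res}_{x=ir\eta}\partial_\eta\ln\nu=-ir\,(-1)^{r+1}.
\end{equation}

The symbol $*$ denotes convolution on $\RR$. The kernel and its periodization are
\[
k(x)=\frac1{2\eta\cosh(\pi x/\eta)},\qquad
k_\pi(x)=\sum_{r\in\mathbb Z}k(x+r\pi)=\frac1{2\pi}\sum_{r\in\mathbb Z}\frac{e^{2irx}}{\cosh r\eta},
\]
and $\int_\RR k=\frac12$. Finally, (\ref{ns}) gives
\begin{equation}\label{p}
\ell_0(x^+)=i\,e^{-ip(x)},\qquad p(x)=x+\sum_{r\ge1}\frac{\sin2rx}{r\cosh r\eta},\qquad p'=2\pi k_\pi .
\end{equation}

\end{document}
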